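# The Birch and Swinnerton-Dyer formula over totally real fields: from rank zero to rank one

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this article, we reduce the $p$-part of the rank-one Birch and Swinnerton-Dyer formula over totally real fields to the Bloch–Kato formula for nonvanishing central values. The reduction applies to every elliptic curve parametrized by a Shimura curve that is split at some prime above $p$. It rests on an unconditional transfer principle between different base fields.

## 1. Introduction

Let $E$ be a modular elliptic curve over a totally real field $F$, and suppose that $L(E/F,s)$ has a simple zero at $s=1$. The formula of Birch and Swinnerton-Dyer (BSD) then reads
$$
\frac{L'(E/F,1)}{\Omega_{E/F}\operatorname{Reg}(E/F)}=\frac{\#\text{Ш}(E/F)\prod_{\mathfrak q}\operatorname{Tam}_{\mathfrak q}(E/F)}{(\#E(F)_{\rm tor})^2}, \tag{1.1}
$$
where the period includes the factor $|D_F|^{-1/2}$. Fix a prime $p$ and an isomorphism $\mathbb C\simeq\mathbb C_p$. The *$p$-part* of (1.1) says that the two sides have the same valuation.

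Let $\pi$ be the automorphic representation of $E$. We use the following condition.

> **(Sh$_p$)** There is a prime $\mathfrak p\mid p$ of $F$ such that either $[F:\mathbb Q]$ is odd, or $\pi$ is square-integrable at a finite prime other than $\mathfrak p$.

It says that $E$ is parametrized by a Shimura curve whose quaternion algebra splits at $\mathfrak p$. It holds for all $p$ if $F$ has odd degree, or if $E$ has two primes of multiplicative reduction. It implies that $E(F)$ has rank one and that $\text{Ш}(E/F)$ is finite [YZZ, Nek].

By an *eigenform* we mean a cuspidal Hilbert eigenform of parallel weight two and trivial central character. Consider the following rank-zero statement.

> **(BK$_p$)** Let $A$ be the abelian variety of an eigenform over a totally real field. Let $M$ be either $h_1(A)$, or the twist of $h_1(A_L)$ by an anticyclotomic algebraic Hecke character of a CM quadratic extension $L$. If the central $L$-value of $M$ is nonzero, then the $p$-part of the Tamagawa number conjecture of Bloch and Kato holds for $M$.

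**Theorem 1.1.** *Assume (BK$_p$). Then the $p$-part of (1.1) holds for every modular elliptic curve of analytic rank one over a totally real field that satisfies (Sh$_p$).*

With complex multiplication, only Hecke characters are needed, and the dimension is arbitrary.

**Theorem 1.2.** *Assume the $p$-part of the Tamagawa number conjecture for the nonvanishing central values of conjugate self-dual algebraic Hecke characters of CM fields. Let $A$ be the abelian variety of a CM eigenform of analytic rank one satisfying (Sh$_p$). Then the $p$-part of the equivariant BSD formula holds for $A$.*

The prime $p$ may be $2$, may be wildly ramified in $F$, and may be Eisenstein. The reduction at $p$ is arbitrary.

These results fall short of an unconditional proof of (1.1). We do not prove their rank-zero hypotheses, so we obtain no new unconditional case of BSD. What is unconditional is the transfer principle, Theorem 1.3 below.

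Over $\mathbb Q$, formula (1.1) was proved for CM curves by Wan, Xiang and Xu [WXX], following the rank-zero theorem of Burungale and Flach [BF]. It has been announced for all elliptic curves over $\mathbb Q$ in [OAI].

The idea of approaching a rank-one point through critical values goes back to Rubin [Rub] and Bertolini–Darmon–Prasanna [BDP]. Jetchev, Skinner and Wan [JSW] combined it with a main conjecture to study (1.1). Over totally real fields, Li [Li] obtains a variant of the $p$-part for semistable curves, assuming an anticyclotomic main conjecture and further technical conditions. Our hypothesis concerns individual nonzero $L$-values, and our proof uses no regulator map or explicit reciprocity law at $p$.

### 1.1. Transfer principle

A *Heegner datum* $\mathcal D=(F,\pi,L,\sigma)$ consists of:

- an eigenform $\pi$ over $F$;
- a CM quadratic extension $L/F$ such that $L(s,\pi_L)$ has a simple central zero;
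- an embedding $\sigma:L\to\mathbb C\simeq\mathbb C_p$ whose prime $\mathfrak P$ is split over $F$.

Let $A$ be the abelian variety of $\pi$, and put $M_0=h_1(A_L)$. Let $M_j$ be its twist by $\varphi^j$, where $\varphi$ is a Hecke character of infinity type $\pm N(\sigma-\bar\sigma)$ chosen in §2.3. Write $\Delta(M)$ for the valuation of the quotient of the two sides of the Tamagawa number conjecture for $M$.

Two data are *linked* if their completions at $\mathfrak P$ agree and their local Galois representations lie in one de Rham family over a polydisc (Definition 3.3). Their global fields may be unrelated.

**Theorem 1.3 (Transfer principle).** *Let $\mathcal D$ and $\mathcal D'$ be linked. For all large powers $j$ of $p$, the motives $M_j$ and $M'_j$ have nonzero central values and trivial rational Selmer groups. There is a real number $s$ such that, for all these $j$,*
$$
\Delta(M_j)-\Delta(M_j')=\Delta(M_0)-\Delta(M_0')+sj .
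$$

**1.1.1. Arithmetic side.** Twisting by $\varphi^j$ changes the Hodge filtration only at $\sigma$ and $\bar\sigma$. At the other embeddings, the Bloch–Kato maps converge as $j\to0$ $p$-adically. This determines the limit of the Selmer determinant up to a local scalar $\delta_j$.

For fixed $j$, this scalar is a nowhere vanishing analytic function on any de Rham family over a polydisc. Its valuation is therefore constant on a neighbourhood that does not shrink with $j$. See Section 3.

**1.1.2. Analytic side.** We divide the $p$-adic Waldspurger formula of Liu–Zhang–Zhang [LZZ] by the Gross–Zagier formula of [YZZ]. The adjoint $L$-value and the toric integrals cancel. The Petersson norm supplies exactly the change in the Deligne period. See Section 4.

**1.1.3. Comparison of periods.** The periods of $\varphi$ enter through their $j$-th powers, so they contribute only to the term $sj$. We take from [WXX] the observation that such a term can be discarded by letting $j$ run through the powers of $p$.

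**1.1.4. Transfer principle in practice.** We construct one auxiliary eigenform with two distinguished primes above $p$. At the first it is linked to the given curve. At the second it is linked to a curve over $\mathbb Q$ for which BSD is known. Its rank-one defect can be computed at either prime. This use of an auxiliary global field to compare local constants is in the spirit of [Del]. See Sections 6 and 7.

## 2. Motives and the $p$-part of the BSD formula

### 2.1. Coefficient rings and Galois representations

We identify $\mathbb C$ with $\mathbb C_p$ and write $v$ for the valuation. All limits are $p$-adic. An embedding of a number field into $\mathbb C$ thus determines a prime above $p$.

Motives are taken for absolute Hodge cycles, with coefficients in a number field $\mathbb T\subset\mathbb C$. We use only the component defined by this inclusion. The $p$-adic realizations have coefficients in a sufficiently large finite extension $\mathcal E\subset\mathbb C_p$ of $\mathbb Q_p$, with ring of integers $\mathcal O$. Rational cohomology groups are extended to $\mathbb C_p$ without change of notation.

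Let $L$ be a CM field, and let $M$ be a twist of $h_1(A_L)$ by an anticyclotomic algebraic Hecke character. Let $V$ be its $p$-adic realization and $T\subset V$ a stable lattice. Let $S$ be a finite set of primes, stable under complex conjugation, that contains the bad primes and those above $p$.

For $\tau:L\to\mathbb C$, let $M_\tau$ be the $\tau$-component of the de Rham realization. It is identified both with the complexified Betti realization at $\tau$ and with the $\tau$-component of $D_{\rm dR}(V)$. It therefore carries a Hodge filtration, an $\mathcal O$-structure $T_\tau$, and a linear isomorphism $F_\infty:M_{\bar\tau}\to M_\tau$.

Since $M$ is pure of weight $-1$, the complex $R\Gamma(L_w,V)$ is acyclic for $w\nmid p$. For $w\mid p$ it is concentrated in degree one, and there is an exact sequence
$$
0\to D_{\rm dR}(V)/\mathrm{Fil}^0\xrightarrow{\ \exp\ }H^1(L_w,V)\xrightarrow{\ \exp^*\ }\mathrm{Fil}^0D_{\rm dR}(V)\to0 . \tag{2.1}
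$$
Put $\mathrm{Fil}^0=\bigoplus_\tau\mathrm{Fil}^0M_\tau$ and $m=\dim\mathrm{Fil}^0$. Poitou–Tate duality gives
$$
0\to H^1_f(L,V)\to H^1(\mathcal O_{L,S},V)\to\mathrm{Fil}^0\to H^1_f(L,V^*(1))^*\to H^2(\mathcal O_{L,S},V)\to0. \tag{2.2}
$$

### 2.2. The defect

Let $z$ be an $\mathcal O$-basis of $\det^{-1}R\Gamma(\mathcal O_{L,S},T)$. Choose a basis of $\mathrm{Fil}^0$, and let $f_1,\dots,f_m$ be the coordinates of $\exp^*$ in it.

Choose a CM type $\Phi$ of $L$. The Deligne period $c(M)$ is $(2\pi i)^m$ times the determinant of
$$
\mathrm{Fil}^0\longrightarrow\bigoplus_{\tau\in\Phi}M_\tau,\qquad (x_\tau)\longmapsto(x_\tau-F_\infty x_{\bar\tau})_{\tau\in\Phi},
$$
computed in the chosen basis and in bases of the $T_\tau$. Write $L_S(M)$ and $L'_S(M)$ for the value and the derivative of $L_S(M^*(1),s)$ at $s=0$.

**Rank zero.** Suppose that $L_S(M)\ne0$ and $H^1_f(L,V)=0$. Then $H^1(\mathcal O_{L,S},V)\simeq\mathrm{Fil}^0$, and $H^2$ vanishes. Put
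$$
b(M)=(f_1\wedge\dots\wedge f_m)(z),\qquad \Delta(M)=v\!\left(\frac{L_S(M)}{c(M)\,b(M)}\right). \tag{2.3}
$$

**Rank one.** Let $\mathcal D$ be a Heegner datum and $M_0=h_1(A_L)$. Here $\mathbb T$ is the totally real Hecke field. By [YZZ, Nek], $A(L)\otimes\mathbb Q$ is spanned over $\mathbb T$ by a Heegner point $P$, and $\text{Ш}(A/L)$ is finite. The case excluded in [Nek], where $\pi$ has CM by $L$, cannot occur because $L(s,\pi_L)$ has odd order.

Choose a $\mathbb T$-linear polarization of $M_0$, rescaled so that it identifies $\det T$ with $\mathcal O(1)$. Choose bases $\omega_\tau,\eta_\tau$ of $M_\tau$, depending only on $\tau|_F$, such that $\omega_\tau\in\mathrm{Fil}^0M_\tau$ and $\langle\omega_\tau,\eta_\tau\rangle=1$. We regard $\omega_\tau$ as an invariant differential on $A$. Let $f_\tau$ be the corresponding coordinate of $\exp^*$, and let $\log_\tau P$ be the logarithm of $P$ along $\omega_\tau$.

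**Lemma 2.1.** *We have $\log_\tau P\neq0$ for every $\tau$.*

*Proof.* This is the argument of [BSW]. Suppose that $\log_\tau P=0$. The $p$-adic analytic subgroup theorem [FP] gives a nonzero abelian subvariety $B\subset A_{\overline{\mathbb Q}}$ on which $\omega_\tau$ vanishes. Since $\omega_\tau$ is a $\mathbb T$-eigenvector, we may replace $B$ by the subvariety it generates under $\mathbb T$.

As $\mathbb T$ is totally real, $\operatorname{Lie}B$ is then free over $\mathbb T\otimes\mathbb C$. So it contains the one-dimensional eigenspace of $\operatorname{Lie}A$ on which $\omega_\tau$ is nonzero. This is a contradiction. ∎

In particular $H^2(\mathcal O_{L,S},V)=0$. By (2.2), the only linear relation among the $f_\tau$ on $H^1(\mathcal O_{L,S},V)$ is $\sum_\tau(\log_\tau P)f_\tau=0$. Hence there is a number $b(M_0)\ne0$ such that, for every linear form $\ell$ on $H^1(\mathcal O_{L,S},V)$ and every $\tau$,
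$$
\Big(\ell\wedge\bigwedge_{\tau'\ne\tau}f_{\tau'}\Big)(z)=\pm\, b(M_0)\,\ell(P)\log_\tau P. \tag{2.4}
$$
Using the $\mathbb T$-linear Néron–Tate pairing over $L$, put
$$
\Delta(M_0)=v\!\left(\frac{L'_S(M_0)}{c(M_0)\,\langle P,P\rangle\, b(M_0)}\right). \tag{2.5}
$$

Formulas (2.3) and (2.5) give the defect of the Tamagawa number conjecture in its determinantal form [BK, FPR, Kat]. We use the following standard properties of this defect, which is also defined over totally real fields.

- It is independent of the choices made.
- It is additive in direct sums and invariant under induction.
- For an elliptic curve with finite $\text{Ш}$, it is the valuation of the quotient of the two sides of the BSD formula [Kin].

In Theorem 1.2, the equivariant formula means that $\Delta(h_1(A))=0$ for every embedding $\mathbb T\subset\mathbb C$.

If $A^L$ denotes the quadratic twist of $A$ by $L$, then
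$$
\Delta(M_0)=\Delta(h_1(A))+\Delta(h_1(A^L)). \tag{2.6}
$$

### 2.3. The twists $M_j$

Let $h_L$ be the class number of $L$, and let $N$ be sufficiently divisible. For an ideal $\mathfrak a$ with $\mathfrak a^{h_L}=(x)$, put
$$
\varphi(\mathfrak a)=(\sigma x/\bar\sigma x)^{\pm N/h_L}.
$$
This is well defined, because $\epsilon/\bar\epsilon$ is a root of unity for every unit $\epsilon$. The character $\varphi$ is unramified and trivial on conjugation-invariant ideals. After replacing $N$ by a multiple, its $p$-adic avatar $\hat\varphi$ takes values in $1+p^2\mathcal O$. When several data are compared, we use the same $N$ for all of them.

Choose the sign so that the filtration of $M(\varphi)_\tau$ jumps at $N$ for $\tau=\sigma$, at $-N$ for $\tau=\bar\sigma$, and at $0$ otherwise. Let $n_\tau$ be a basis of $M(\varphi)_\tau$. Put
$$
M_j=M_0\otimes M(\varphi)^{\otimes j},\qquad k=Nj .
$$
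For $j>0$, we use the basis of $\mathrm{Fil}^0$ consisting of
$$
\omega_\tau n_\tau^j\quad(\tau\ne\bar\sigma)\qquad\text{and}\qquad\eta_\sigma n_\sigma^j . \tag{2.7}
$$

From now on, $j$ is $0$ or a power of $p$. For real sequences, we write $a_j\sim a'_j$ if there is a constant $s$ such that $a_j-a'_j=sj$ for all large powers $j$ of $p$.

## 3. Arithmetic side: a local determinant

### 3.1. The dual exponential on cocycles

Let $K/\mathbb Q_p$ be finite, and put $B=t^{-a}B_{\rm dR}^+/tB^+_{\rm dR}$ with $a\geq 0$. By Tate's theorem, $H^1(G_K,B)=K\cdot\log\chi_{\rm cyc}$. Let
$$
\lambda:Z^1(G_K,B)\to K
$$
send a continuous cocycle to the coefficient of its class.

The map $\lambda$ is continuous. Indeed, its kernel is the image of a continuous map of Banach spaces and has finite codimension, so it is closed.

Kato's description of $\exp^*$ [Kat, II.1.4.1] can be stated as follows. Write a cocycle with values in a de Rham representation in a basis of $D_{\rm dR}$. Then $\exp^*$ is obtained by applying $\lambda$ to the coordinates, for $a$ large enough.

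### 3.2. The local invariant

Let $K\subset\mathbb C_p$ be finite over $\mathbb Q_p$, and call the inclusion $\sigma$. Consider pairs $(W,\rho)$ of the following kind.

- $W$ is a two-dimensional de Rham representation of $G_K$ with cyclotomic determinant. Its filtration jumps at $-1$ and $0$ for each embedding of $K$.
- $\rho:G_K\to1+p^2\mathcal O$ is crystalline. Its filtration jumps at $N$ for $\sigma$ and at $0$ for the other embeddings.

A Heegner datum gives such a pair over $K=L_{\mathfrak P}$, by restricting the realizations of $M_0$ and $M(\varphi)$. Choose a lattice $T$ and bases $\omega_\tau,\eta_\tau,n_\tau$ as in Section 2, and put $W_j=W\otimes\rho^j$.

Suppose that $Nj>[K:\mathbb Q_p]$. The Frobenius slopes of $W$ lie in $[-1,0]$, and the slope of $\rho^j$ is $Nj/[K:\mathbb Q_p]$. So all slopes of $W_j$ are positive. Consequently $H^0(K,W_j)=H^2(K,W_j)=0$, and (2.1) is exact for $W_j$. The same holds for $j=0$ when $W$ comes from a Heegner datum.

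Through (2.1), the vectors $\omega_\tau n_\tau^j$ and $\eta_\tau n_\tau^j$ define a basis $y_j$ of $\det H^1(K,W_j)$.

**Definition 3.1.** Let $\delta_j\in\mathbb C_p^\times$ be such that $\delta_jy_j$ is an $\mathcal O$-basis of $\det^{-1}R\Gamma(K,T\otimes\rho^j)$. Put $d_j(W,\rho)=v(\delta_j)$.

The local Euler characteristic formula shows that $d_j$ does not depend on $T$, because a change of lattice is compensated by the normalization $\langle\omega_\tau,\eta_\tau\rangle=1$. Rescaling the $n_\tau$ changes $d_j$ by a constant multiple of $j$.

**Lemma 3.2.** *If $W$ comes from a Heegner datum, then $d_0=0$.*

*Proof.* The Tate pairing on $H^1(K,W)$ is perfect and symmetric. The image of $\exp$ is isotropic, and $\exp^*$ is adjoint to $\exp$. So $y_0$ pairs with itself to $\pm1$. The complex $R\Gamma(K,T)$ is self-dual, so $\delta_0y_0$ pairs with itself to a unit. ∎

### 3.3. Constancy on polydiscs

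**Definition 3.3.** Two representations $W,W'$ as above are *linked* if they are specializations, at $\mathcal O$-points, of a continuous representation
$$
\mathcal W:G_K\to\mathrm{GL}_2(\mathcal O[[x_1,\dots,x_n]])
$$
with the following properties:

- its determinant is cyclotomic on inertia;
- all its specializations in characteristic zero are de Rham, with jumps $-1,0$ and a fixed inertial type.

Two Heegner data are linked if they give the same field $K\subset\mathbb C_p$ and linked representations.

**Proposition 3.4.** *If $W$ and $W'$ are linked, then $d_j(W,\rho)\sim d_j(W',\rho')$ for any $\rho,\rho'$ as above.*

*Proof.* The character $\rho'/\rho$ is crystalline with all jumps zero, hence unramified. So it has a period that is a unit in the completed maximal unramified extension. We may take $n'_\tau$ to be $n_\tau$ times this period. Fix $j$ with $Nj>[K:\mathbb Q_p]$. We show that the two values of $d_j$ are then equal.

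*Step 1: the family.* Add a variable $x_0$, and let $\mu$ be the unramified character sending Frobenius to $1+x_0$. Put $\mathcal V=\mathcal W\otimes\rho^j\mu$. Both $W\otimes\rho^j$ and $W'\otimes\rho'^j$ are fibres of $\mathcal V$. Let $R$ be the Tate algebra of a closed polydisc containing these two points.

The slope argument above applies to every fibre. So $H^0$ and $H^2$ vanish on every fibre of $\mathcal V$ and of $\mathcal V^*(1)$. The Galois cohomology complexes are perfect and commute with base change. Hence the two modules $H^1$ are projective over $R$, commute with specialization, and are in perfect duality.

By Berger–Colmez [BC, Theorem B], $D=D_{\rm dR}(\mathcal V)$ is projective over $R\otimes K$ and commutes with specialization. Moreover, the de Rham comparison isomorphism holds over $R$.

*Step 2: the Bloch–Kato maps are analytic.* Since $R$ has an orthonormal basis, we have
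$$
Z^1(G_K,R\,\widehat\otimes\, B)=R\,\widehat\otimes\, Z^1(G_K,B).
$$
Applying $1\otimes\lambda$ as in §3.1 gives an $R$-linear map $H^1(K,\mathcal V)\to D$ that specializes to $\exp^*$ on every fibre. The transpose of the corresponding map for $\mathcal V^*(1)$ specializes to $\exp$.

On each fibre these maps have the ranks prescribed by (2.1), so their images are direct summands. We obtain an isomorphism
$$
\det\nolimits_RH^1(K,\mathcal V)\simeq\det\nolimits_RD \tag{3.1}
$$
that specializes to the one given by (2.1).

*Step 3: comparison of generators.* The left side of (3.1) has a generator coming from the determinant of cohomology over $\mathcal O[[x_0,\dots,x_n]]$.

The character $\det\mathcal V$ is $\chi_{\rm cyc}\rho^{2j}$ times an unramified character. The latter has a unit period over the completed unramified extension of $\mathcal O[[x_0,\dots,x_n]]$. This gives a generator of $(\det_RD)\,\widehat\otimes\,\mathbb C_p$. At our two points, it specializes to unit multiples of the bases defining $y_j$ and $y'_j$.

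The ratio of the two generators is a unit of $R\,\widehat\otimes\,\mathbb C_p$. A unit of a Tate algebra has constant absolute value, so $v(\delta_j)=v(\delta_j')$. ∎

### 3.4. Passage to the limit

We return to a Heegner datum, and write $V_j$ for the $p$-adic realization of $M_j$. For $\tau\notin\{\sigma,\bar\sigma\}$, let $f_{\tau,j}$ be the coordinate of $\exp^*$ along $\omega_\tau n^j_\tau$.

**Lemma 3.5.** *Let $\tau\notin\{\sigma,\bar\sigma\}$ induce the prime $w$. One can choose $n_\tau$ so that the following holds. If cocycles $c_j\in Z^1(L_w,V_j)$ converge uniformly to $c_0$, then $f_{\tau,j}(c_j)\to f_\tau(c_0)$. The same holds with $-j$ in place of $j$.*

*Proof.* Embed $L_w$ in $\mathbb C_p$ by $\tau$, and restrict to a finite extension $K'$ containing $\mathcal E$. Restriction is compatible with $\exp^*$.

Since $M(\varphi)_\tau$ has jump zero, $n_\tau$ is represented by a Hodge–Tate period $\Omega\in\mathbb C_p^\times$. After enlarging $K'$ and rescaling $n_\tau$, we may assume that $\Omega\equiv1\pmod{p^2}$.

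At $\tau$ we have $\mathrm{Fil}^0=\mathrm{gr}^0$. Let $\mathrm{pr}:V_0\otimes_{\mathcal E}\mathbb C_p\to\mathbb C_p$ be the Hodge–Tate coordinate along $\omega_\tau$. By §3.1,
$$
f_{\tau,j}(c_j)=\lambda\big(\Omega^{-j}\,\mathrm{pr}\circ c_j\big).
$$
The lemma follows because $\Omega^{\pm j}\to1$ and $\lambda$ is continuous. ∎

**Proposition 3.6 (Arithmetic side identity).** *For large $j$ we have $H^1_f(L,V_j)=0$, and*
$$
v(b(M_j))\sim v(b(M_0))+v(\log_\sigma P\cdot\log_{\bar\sigma}P)+d_j(W,\rho).
$$

*Proof.* Put $\Lambda=\mathcal O[[X]]$. Twist $T$ by the $\Lambda^\times$-valued character $\exp(Xp^{-1}\log\hat\varphi)$, whose fibre at $X=pj$ gives $V_j$.

The global complex and the local complexes above $p$ are perfect over $\Lambda$. At $X=0$, their rational cohomology is concentrated in degree one. After localizing $\Lambda[1/p]$ at $(X)$, each $H^1$ is therefore free, with a basis represented by $\Lambda$-adic cocycles. For large $j$, these specialize to bases of the cohomology of $V_j$, and the cocycles converge uniformly. We take all limits in these bases.

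Specializing generators of the $\Lambda$-adic determinants gives integral bases $z_j\to z_0$. In the same way we obtain volume forms $\mathrm{vol}_j\to\mathrm{vol}_0$ on $H^1(K,W_j)$, each taking the value $1$ on an integral basis $\delta_jy_j$.

Choose the $n_\tau$ as in Lemma 3.5, so that $f_{\tau,j}\to f_\tau$ for $\tau\notin\{\sigma,\bar\sigma\}$. For $\tau\ne\sigma$ inducing $\mathfrak P$, put $x_{\tau,j}=\exp(\eta_\tau n_\tau^j)$. Under the Tate pairing this vector corresponds to $\pm f_{\tau,-j}$. Hence $x_{\tau,j}\to x_{\tau,0}$. Let $X_j$ be the wedge product of these vectors.

For $j>0$, let $\Theta_j$ be the wedge product of all the coordinates of $\exp^*$ at $\mathfrak P$. The $x_{\tau,j}$ form a basis of their common kernel. The definition of $\delta_j$ therefore gives
$$
\Theta_j=\pm\,\delta_j\,\mathrm{vol}_j(X_j\wedge\,\cdot\,).
$$

At $j=0$, the image of $\exp$ contains the additional vector $\exp(\eta_\sigma)$. Let $\ell$ be a linear form on $H^1(K,W)$ that equals $1$ on this vector and kills the $x_{\tau,0}$. Then $\ell(P)=\log_\sigma P$, and
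$$
\delta_0\,\mathrm{vol}_0(X_0\wedge\,\cdot\,)=\pm\,\ell\wedge\bigwedge_{\tau\text{ inducing }\mathfrak P}f_\tau .
$$

By (2.7), the remaining coordinates of $\exp^*$ for $M_j$ are the $f_{\tau,j}$ with $\tau$ not inducing $\mathfrak P$ and $\tau\ne\bar\sigma$. We wedge with them and evaluate on $z_j$. Up to sign, (2.4) yields
$$
\frac{b(M_j)}{\delta_j}\longrightarrow\frac1{\delta_0}\Big(\ell\wedge\bigwedge_{\tau\ne\bar\sigma}f_\tau\Big)(z_0)=\frac{b(M_0)\log_\sigma P\,\log_{\bar\sigma}P}{\delta_0}.
$$
The limit is nonzero by Lemma 2.1. So for large $j$ the map $\exp^*$ is injective on $H^1(\mathcal O_{L,S},V_j)$, and $b(M_j)/\delta_j$ has the valuation of the limit. Lemma 3.2 completes the proof. ∎

## 4. Analytic side: the Gross–Zagier–Waldspurger comparison

### 4.1. The two formulas

Let $X$ be the Shimura curve attached to $(\pi,L)$ in [YZZ]. Its quaternion algebra is split at the prime $\mathfrak p$ below $\mathfrak P$.

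Let $f:X\to A$ and $f^\vee:X\to A^\vee$ be parametrizations. We use the following notation.

- $P(f)$ and $P(f^\vee)$ are the averages of $f$ and $f^\vee$ over the CM points.
- $(f,f^\vee)\in\mathbb T$ is the invariant pairing of [YZZ]: the composition pairing at level $U$, divided by the hyperbolic volume of $X_U$.
- $\alpha(f,f^\vee)$ is the product of the normalized toric integrals at the finite places.

The $L$-functions below have no archimedean factors. We use the Haar measures of [YZZ] throughout. A change of measures rescales $\alpha$ and the $p$-adic $L$-function of [LZZ] by inverse factors.

Let $C$ be the constant of the complex Waldspurger formula [YZZ, Theorem 1.4]. It is the product of $\zeta_F(2)/\big(8L(1,\eta_{L/F})^2L(1,\pi,\mathrm{Ad})\big)$ with archimedean volume factors, and it does not depend on the toric character. An *absolute constant* is a nonzero complex number independent of the datum and of $j$.

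**Theorem 4.1 (Gross–Zagier formula [YZZ, Theorem 1.2]).** *There is an absolute constant $c_1$ such that*
$$
\langle P(f),P(f^\vee)\rangle=c_1\,C\,L'(\tfrac12,\pi_L)\,\alpha(f,f^\vee).
$$

Let $\chi_j$ be whichever of $\varphi^{\pm j}$ has weight $k=Nj$ in the convention of [LZZ]. These two characters are conjugate, so they give the same Rankin–Selberg $L$-function, namely that of $M_j$. Since $\varphi$ is unramified and trivial at the nonsplit primes, all the $\chi_j$ satisfy the local sign conditions for $X$. Put
$$
e_j=\frac{\varepsilon(\frac12,\pi_{\mathfrak p}\otimes\chi_{j,\bar{\mathfrak P}})}{L(\frac12,\pi_{\mathfrak p}\otimes\chi_{j,\bar{\mathfrak P}})^2}.
$$

Let $\vartheta$ be the Maass–Shimura operator, $\mu$ the hyperbolic metric, and $\mathsf c$ complex conjugation on $X_\sigma(\mathbb C)$. With the Tamagawa measure $dx$, put
$$
I_k=\int_{X_\sigma(\mathbb C)}\frac{\vartheta^{k-1}(f^*\omega_\sigma)\otimes\mathsf c^*\vartheta^{k-1}(f^{\vee*}\omega_{\bar\sigma})}{\mu^k}\,dx .
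$$
The ratio $I_k/(f,f^\vee)$ does not depend on $f$ or $f^\vee$.

**Theorem 4.2 ($p$-adic Waldspurger formula [LZZ, §1]).** *There is a rigid analytic function $\mathscr L$ on a curve of characters containing the $\chi_j$ such that*
$$
\mathscr L(\chi_j)=C\,L(\tfrac12,\pi_L\otimes\chi_j)\,e_j\,\beta^j\frac{I_k}{(f,f^\vee)}\qquad(j>0),
$$
$$
\log_\sigma P(f)\cdot\log_{\bar\sigma}P(f^\vee)=\mathscr L(1)\,e_0^{-1}\,\alpha(f,f^\vee).
$$
*Here $\beta\neq0$ does not depend on $j$.*

The only hypothesis at $p$ in [LZZ] is that $\mathfrak p$ splits in $L$. We explain how the statement above translates theirs.

We have normalized their $p$-adic Petersson product to be $(f,f^\vee)$. Their period ratio is then $I_k/(f,f^\vee)$ times the quotient of two pairings of sections on the CM locus. The sections for $\chi_j$ may be taken to be $j$-th powers of those for $\chi_1$, which gives the factor $\beta^j$. Finally, their two CM subschemes $Y^\pm$ are conjugate over $F$. So their two torus periods are the logarithms at $\sigma$ and $\bar\sigma$.

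### 4.2. Computation of the archimedean factors

Put $h=\langle\omega_\sigma,F_\infty\omega_{\bar\sigma}\rangle$. It is nonzero by the Hodge decomposition.

**Lemma 4.3.** *There is an absolute constant $c_2$ such that*
$$
I_k=\pm c_2\,4^{-k}(k-1)!\,k!\,h\,(f,f^\vee).
$$

*Proof.* On the upper half plane, take $\mu=y^{-2}dz\,d\bar z$. In weight $w$ we have $\vartheta=\partial_z+w/(2iy)$. For holomorphic forms $g_1,g_2$ of weight two, integration by parts gives
$$
\langle\vartheta^rg_1,\vartheta^rg_2\rangle=\tfrac14r(r+1)\langle\vartheta^{r-1}g_1,\vartheta^{r-1}g_2\rangle .
$$
Hence $I_k=\pm4^{1-k}(k-1)!\,k!\,I_1$.

The Tamagawa measure has total mass $2$. So $I_1$ is an absolute constant times
$$
\operatorname{vol}(X_U)^{-1}\int_{X_{U,\sigma}(\mathbb C)}f^*\omega_\sigma\wedge\mathsf c^*f^{\vee*}\omega_{\bar\sigma}.
$$
By the projection formula, this is an absolute constant times $(f,f^\vee)h$. ∎

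**Lemma 4.4.** *There is $\beta_1\neq0$ such that $c(M_j)=\pm\beta_1^j\,c(M_0)/h$ for $j>0$.*

*Proof.* Take a CM type $\Phi$ containing $\sigma$. Both period matrices have one $2\times2$ block for each $\tau\in\Phi$. The vectors $n_\tau^j$ contribute $j$-th powers of fixed periods.

Apart from these, the blocks agree for $\tau\ne\sigma$. At $\sigma$, the block for $M_0$ has determinant $\pm\omega_\sigma\wedge F_\infty\omega_{\bar\sigma}$. By (2.7), the block for $M_j$ has determinant $\omega_\sigma\wedge\eta_\sigma$. The first is $\pm h$ times the second. ∎

### 4.3. The comparison

**Proposition 4.5 (Analytic side identity).** *For large $j$ we have $L_S(M_j)\ne0$, and*
$$
v\!\left(\frac{L_S(M_j)}{c(M_j)}\right)\sim v\!\left(\frac{L'_S(M_0)}{c(M_0)\langle P,P\rangle}\right)+v(\log_\sigma P\cdot\log_{\bar\sigma}P)-v\big((k-1)!\,k!\big)+\epsilon(W)+\kappa .
$$
*Here $\kappa$ does not depend on the datum, and $\epsilon(W)$ depends only on $K$ and the inertial type of $W$.*

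*Proof.* Choose $f,f^\vee$ with $\alpha(f,f^\vee)\ne0$. Both Heegner points are then nonzero $\mathbb T$-multiples of $P$. Dividing the second formula of Theorem 4.2 by Theorem 4.1 gives
$$
\mathscr L(1)=c_1\,C\,e_0\,L'(\tfrac12,\pi_L)\,\frac{\log_\sigma P\,\log_{\bar\sigma}P}{\langle P,P\rangle}\ne0 .
$$
Since $\chi_j\to1$, we have $v(\mathscr L(\chi_j))=v(\mathscr L(1))$ for large $j$. This proves the nonvanishing.

Now substitute Lemmas 4.3 and 4.4 into the interpolation formula. The factors $C$ and $h$ cancel, and the absolute constants make up $\kappa$. It remains to compare $e_j$ and the Euler factors in $S$ with their values at $j=0$.

At a prime other than $\mathfrak P$ and $\bar{\mathfrak P}$, the value of $\chi_j$ on a uniformizer tends to $1$. The Euler factor there tends to its value at $j=0$, which is finite and nonzero by purity. Also, since $\chi_j$ is unramified, the $\varepsilon$-factor changes by a $j$-th power.

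What is left is the quotient
$$
L(\tfrac12,\pi_{\mathfrak p}\otimes\chi_{j,\mathfrak P})\big/L(\tfrac12,\pi_{\mathfrak p}\otimes\chi_{j,\bar{\mathfrak P}}). \tag{4.1}
$$
It equals $1$ at $j=0$. If the inertial type is nontrivial, it equals $1$ for all $j$.

Otherwise, let $q$ be the size of the residue field of $K$. The inverse Euler factors have the form $1-a_{\mathfrak p}x/q+x^2/q$ or $1\mp x/q$. Here $x$ is the value of $\chi_j$ on a uniformizer. Its valuation is a positive multiple of $j$ at one of the two primes and a negative multiple at the other. So the valuation of (4.1) is $\sim\pm v(q)$, with a sign that is the same for all data. This gives $\epsilon(W)$. ∎

## 5. The defect formula and the transfer principle

### 5.1. The defect formula

**Theorem 5.1.** *For every Heegner datum, $\Delta(M_j)$ is defined for large $j$, and*
$$
\Delta(M_j)\sim\Delta(M_0)+\kappa+\epsilon(W)-v\big((k-1)!\,k!\big)-d_j(W,\rho).
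$$

*Proof.* Subtract Proposition 3.6 from Proposition 4.5, and use (2.3) and (2.5). The logarithms of $P$ cancel. ∎

*Proof of Theorem 1.3.* Linked data have the same field $K$ and the same inertial type, so $\epsilon(W)=\epsilon(W')$. Proposition 3.4 gives $d_j(W,\rho)\sim d_j(W',\rho')$. Now subtract the two instances of Theorem 5.1. ∎

**Corollary 5.2.** *Let $\mathcal D$ and $\mathcal D'$ be linked. If $\Delta(M_j)=\Delta(M'_j)$ for infinitely many powers $j$ of $p$, then $\Delta(M_0)=\Delta(M'_0)$.*

*Proof.* An affine function of $j$ with two distinct zeros vanishes identically. ∎

### 5.2. The transfer mechanism in practice

**Lemma 5.3.** *Let $\pi$ be an eigenform over $F$.*

1. *There is a quadratic character $\eta$, trivial at all primes above $p$, such that $\pi\otimes\eta$ has analytic rank one.*
2. *Suppose that $\pi$ has analytic rank one and satisfies (Sh$_p$) with the prime $\mathfrak p$. Then there is a CM quadratic extension $L/F$, split at $\mathfrak p$, such that $L(\frac12,\pi\otimes\eta_{L/F})\neq0$. If $[F:\mathbb Q]$ is odd, $L$ can be chosen split at all primes above $p$.*

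*Proof.* For a quadratic character $\eta$, we have
$$
\varepsilon(\pi\otimes\eta)=\varepsilon(\pi)\prod_{w\mid\infty}\eta_w(-1)\prod_{w\text{ bad}}s_w(\eta_w),\qquad s_w(\eta_w)=\eta_w(-1)\frac{\varepsilon(\pi_w\otimes\eta_w)}{\varepsilon(\pi_w)} .
$$
Here $s_w(1)=1$. If $\pi_w$ is square-integrable, $s_w$ also takes the value $-1$ [Wal].

Prescribe $\eta$ at the infinite places, the bad primes and the primes above $p$. This determines the sign. By Friedberg–Hoffstein [FH, Theorem B], some twist with these local components has order of vanishing $0$ if the sign is $+1$, and order $1$ if it is $-1$.

For (1), prescribe the trivial character at the finite places, and adjust the sign at one real place. For (2), prescribe the sign character at every real place. If the degree is odd, prescribe the trivial character at the finite places. If it is even, do the same except at one square-integrable prime $w\ne\mathfrak p$, where we take $s_w=-1$. ∎

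Let $E_0/\mathbb Q$ be the CM curve $y^2=x^3-2x$, which has analytic rank one. Lemma 5.3 completes it to a Heegner datum $\mathcal D^\circ$ whose quadratic twist has analytic rank zero. The BSD formula holds for $E_0$ by [WXX, Theorem 1.1], and for the twist by [BF]. By (2.6),
$$
\Delta(M_0^\circ)=0. \tag{5.1}
$$

Let $\mathcal D$ be any Heegner datum. An *auxiliary form* for $\mathcal D$ is an eigenform $\pi'$ over a totally real field $F'$ of odd degree, together with two embeddings $\sigma_1,\sigma_2:F'\to\mathbb C_p$, such that:

- at $\sigma_1$, the completion is that of $\mathcal D$, and the local representation of $\pi'$ is linked to that of $\mathcal D$;
- at $\sigma_2$, the completion is $\mathbb Q_p$, and the local representation of $\pi'$ is linked to that of $\mathcal D^\circ$.

**Proposition 5.4.** *Suppose that $\mathcal D$ has an auxiliary form $\pi'$. Suppose also that (BK$_p$) holds for $\pi$, for $E_0$, and for the quadratic twists of $\pi'$. Then $\Delta(M_0)=0$.*

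*Proof.* By Lemma 5.3(1), we may twist $\pi'$ so that it has analytic rank one, without changing it above $p$. Choose $L'$ by Lemma 5.3(2), split at all primes above $p$, and extend $\sigma_1$ and $\sigma_2$ to $L'$.

This gives two Heegner data, $(F',\pi',L',\sigma_1)$ and $(F',\pi',L',\sigma_2)$. They have different twists, but the *same* rank-one motive $M'_0$. The first is linked to $\mathcal D$, and the second to $\mathcal D^\circ$.

For all four data, the twists have nonzero central value when $j$ is large. So their defects vanish by hypothesis. Two applications of Corollary 5.2, followed by (5.1), give
$$
\Delta(M_0)=\Delta(M'_0)=\Delta(M_0^\circ)=0 .\qquad∎
$$

It remains to construct auxiliary forms. Let $K_1\subset\mathbb C_p$ be the local field of $\mathcal D$, and put $K_2=\mathbb Q_p$. Choose $r\in\{0,1\}$ so that $[K_1:\mathbb Q_p]+1+r$ is odd. Weak approximation for polynomials and Krasner's lemma give a totally real field $F'$ with
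$$
F'\otimes\mathbb Q_p\simeq K_1\times K_2\times\mathbb Q_p^{\,r}. \tag{5.2}
$$
Let $\mathfrak p_i$ and $\sigma_i$ be the prime and the embedding given by the factor $K_i$.

## 6. The Birch–Swinnerton-Dyer formula in the CM case

**Proposition 6.1.** *If $\pi$ has CM, then $\mathcal D$ has an auxiliary form with CM.*

*Proof.* Let $\psi_1$ and $\psi_2$ be the conjugate self-dual Hecke characters inducing $\pi$ and the form of $E_0$. Let $\mathcal K_i$ be the quadratic étale $K_i$-algebra obtained by completing the CM field of $\psi_i$. Let $\hat\psi_i:\mathcal K_i^\times\to\mathcal O^\times$ be the local component of the $p$-adic avatar. The local representation $W_i$ is induced from $\hat\psi_i$.

Take $F'$ as in (5.2), and choose a CM quadratic extension $\mathcal K'/F'$ with completion $\mathcal K_i$ at $\mathfrak p_i$. The embeddings $\mathcal K'\to\mathbb C_p$ above $\mathfrak p_i$ are the $\mathbb Q_p$-algebra maps $\mathcal K_i\to\mathbb C_p$. So we can choose a CM type $\Sigma'$ of $\mathcal K'$ that agrees above $\mathfrak p_i$ with the type of $\psi_i$.

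There is a Hecke character $\psi''$ of $\mathcal K'$ of type $\Sigma'$ whose restriction to $\mathbb A_{F'}^\times$ is $\eta_{\mathcal K'/F'}|\cdot|^{-1}$. Indeed, these conditions define a character of the closed subgroup $\mathcal K'^\times\mathbb A_{F'}^\times\mathcal K'^\times_\infty$, and we take any extension of it.

Above $\mathfrak p_i$, the characters $\hat\psi_i$ and $\hat\psi''$ have the same algebraic part and the same restriction to $K_i^\times$. Their quotient is therefore a smooth unit-valued character of $\mathcal K_i^\times/K_i^\times$. Write it as $\nu_iu_i$, where $\nu_i$ has finite order and $u_i$ is unramified and residually trivial. If $\mathcal K_i$ is a field, the group is compact and we take $u_i=1$.

By Hilbert's Theorem 90, $\nu_i=\xi_i/\xi_i^c$ for a finite-order character $\xi_i$ of $\mathcal K_i^\times$. There is a finite-order Hecke character $\xi$ of $\mathcal K'$ with these local components [CHT, Lemma 4.1.1]. Put $\psi'=\psi''\xi/\xi^c$, and let $\pi'$ be its automorphic induction to $F'$. This is an eigenform.

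At $\mathfrak p_i$, its Galois representation is induced from $\hat\psi_iu_i^{-1}$. If $\mathcal K_i$ is a field, this is $W_i$. If $\mathcal K_i$ is split, write $W_i=\theta\oplus\theta^{-1}\chi_{\rm cyc}$. The two representations are then linked by the family
$$
\theta\mu\oplus\theta^{-1}\mu^{-1}\chi_{\rm cyc}
$$
over $\mathcal O[[x]]$, where $\mu$ is the unramified character sending Frobenius to $1+x$. ∎

*Proof of Theorem 1.2.* Fix an embedding $\mathbb T\subset\mathbb C$. By Theorem 4.1, having analytic rank one does not depend on this choice. Complete $\pi$ to a Heegner datum by Lemma 5.3(2), and take the auxiliary form of Proposition 6.1.

All the forms in Proposition 5.4 now have CM. Each motive to which (BK$_p$) is applied is therefore induced from a conjugate self-dual Hecke character of a CM field, namely the compositum of the CM field of the form with the field $L$ of its datum. The hypothesis of the theorem applies to these motives, so $\Delta(M_0)=0$.

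It also applies to $h_1(A^L)$, whose central value is nonzero. By (2.6), $\Delta(h_1(A))=0$. ∎

## 7. The Birch–Swinnerton-Dyer formula for general elliptic curves

**Lemma 7.1.** *Let $E$ be an elliptic curve over a finite extension $K$ of $\mathbb Q_p$. If the Weierstrass coefficients of $E'/K$ are sufficiently close to those of $E$, then $V_pE'$ and $V_pE$ are linked.*

*Proof.* Fix a basis of $T_pE$. Let $\mathcal X$ be Kisin's rigid space of framed lifts of $E[p]$ that are potentially semistable with the inertial type and Hodge type of $V_pE$ [Kis08].

The Weil–Deligne representation of $E$ is pure, so it has no nonzero map to its Tate twist. Hence $\mathcal X$ is smooth at the point $x$ given by $T_pE$; see [Kis08, §3] and [All, Theorem D]. A neighbourhood of $x$ is therefore a polydisc. After shrinking it, the universal lift gives a family over $\mathcal O[[x_1,\dots,x_n]]$ as in Definition 3.3. For some $a$, this family contains every $\mathbb Q_p$-point of $\mathcal X$ that is congruent to $x$ modulo $p^a$.

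If $E'$ is close to $E$, then $E'[p^a]\simeq E[p^a]$, and the two curves have the same inertial type. This follows from local constancy [Kis99], together with the independence of $\ell$ of the Weil–Deligne representation of an elliptic curve. So $T_pE'$, in a suitable basis, belongs to the family. ∎

*Proof of Theorem 1.1.* Complete $E/F$ to a Heegner datum $\mathcal D$ by Lemma 5.3(2), and take $F'$ as in (5.2).

By weak approximation, there are elliptic curves $E'/F'$ that are as close as we wish to $E_{K_1}$ at $\mathfrak p_1$ and to $E_{0,\mathbb Q_p}$ at $\mathfrak p_2$. Infinitely many $j$-invariants occur among them. Over a fixed totally real field, only finitely many $j$-invariants belong to non-modular elliptic curves [FLS, Theorem 5]. So we may take $E'$ modular.

By Lemma 7.1, the eigenform of $E'$ is an auxiliary form for $\mathcal D$. Proposition 5.4 gives $\Delta(h_1(E_L))=0$. Since $L(E^L/F,1)\ne0$, hypothesis (BK$_p$) gives $\Delta(h_1(E^L))=0$. By (2.6), $\Delta(h_1(E))=0$, which is the $p$-part of (1.1). ∎
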